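# Counting the triangulations of a planar point set is #P-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is #P-complete to count the triangulations of a set of points in the plane, even when no three of the points are collinear. The same holds for counting all crossing-free straight-line graphs on the set. Earlier hardness results for triangulations need additional constraints in the input, such as polygonal holes or forbidden edges. We simulate such constraints with points alone.

## 1. Introduction

Let P be a set of N points in the plane, no three collinear. A *plane graph* on P is a set of pairwise non-crossing segments with ends in P. A *triangulation* is a maximal plane graph. Whether counting the triangulations of P is #P-hard is a long-standing question; it is stated, for example, by Alvarez, Bringmann, Ray and Seidel [2].

**Previous results.** Alvarez and Seidel [3] count triangulations in time O(2^N N²). Marx and Miltzow [12] count both triangulations and plane graphs in time N^{O(√N)}. For triangulations this is still the best known bound [15].

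Hardness was known for the following constrained versions.

- If only a given set of edges may be used, deciding whether a triangulation exists is NP-complete (Lloyd [11]; see [1] for parameterized hardness).
- Counting the triangulations of a polygon with holes is #P-complete (Eppstein [8]).
- Counting triangulations with prescribed numbers of neighbours in the four cardinal directions is #P-hard (Chambers, Ophelders, Schenfisch and Sollberger [6]).

We settle the unconstrained problem.

**Theorem.** Given a set P of integer points in the plane, written in binary and with no three collinear, each of the following is #P-complete under polynomial-time Turing reductions:

1. counting the triangulations of P;
2. counting the plane graphs on P.

Membership in #P is clear. For hardness we use Jerrum's theorem that counting all matchings, not necessarily perfect, of a planar graph is #P-complete [10]; see also [17].

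**Method and credits.** Part of our construction resembles an idea of Depian, Dorfer, Klemz, Pfretzschner and Schlipf [7] for point-set embedding with lists. They pin obstacles in place so that narrow corridors admit only chosen segments, and they make choices exclude one another by crossing. Eppstein [8] also controls visibility with narrow passages. We build convex rooms joined by windows. Each window admits one segment, and any two such segments entering the same room cross. The possible sets of these segments are therefore matchings.

In [7] the obstacles are pinned by singleton lists. A bare point set has no lists, so our main new ingredient is a replacement for them, which we call a *switch*. It is a small cluster of points with many states. When the state changes, all contributions to the count cancel except those of graphs containing one prescribed long edge. The change depends linearly on just two parameters, so interpolation forces all the prescribed edges at once.

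The switch builds on the analysis of a point moving across a chord [13, 14], and on flattened point sets [4, 5, 16].

## 2. Conventions

Fix one of the two counting problems. Write 𝒢(P) for the set of graphs to be counted, and Z(P) = |𝒢(P)|.

The orientations of the triples of P, called its *order type*, determine which segments cross. Every plane graph extends to a triangulation. The triangulations are the plane graphs with τ = 3|P| − 3 − h edges, where h is the number of hull vertices. None of the perturbations used below to change a state alters the set of hull vertices, so τ stays fixed. In generating polynomials, x marks edges.

For k ≥ 1, let g(k) be the value of Z on k+1 points in convex position. For triangulations, g(k) is the Catalan number C_{k−1}. For plane graphs, g(k) = 2^k r_{k−1}, where r_0, r_1, … = 1, 2, 6, 22, … are the large Schröder numbers [9]. Both are computable in time polynomial in k. They have the standard moment representations

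$$C_k=\frac1{2\pi}\int_0^4u^{k-1}\sqrt{4u-u^2}\,du,\qquad r_k=\frac1{2\pi}\int_{3-2\sqrt2}^{3+2\sqrt2}u^{k-1}\sqrt{6u-u^2-1}\,du .$$

By the Cauchy–Schwarz inequality,

$$g(k+1)/g(k)\ \text{ is strictly increasing in } k. \tag{1}$$

## 3. The switch

Let n ≥ 2, m = 6n+2 and i₀ = m/2. For 1 ≤ i ≤ m put θ_i = 1 + (m−i)/(2m).

The *model* consists of q = (0,−1) and the following *cap points* on the parabola Y = 3X − X²:

- a_i at X = −θ_i, for 1 ≤ i ≤ m;
- t at X = 1/10;
- b_i at X = 1/θ_i, for 1 ≤ i ≤ m.

From left to right, the points are a_1, …, a_m, q, t, b_1, …, b_m.

The line through the parabola points with abscissae X and X′ has slope 3 − X − X′ and intercept XX′. Hence the chords e_i = a_i b_i all cross at q, and the triples (a_i, q, b_i) are the only collinear ones. The line qt has slope 12.9. Every other line spanned by the model has slope between 1 and 6.

Let G ⊂ P be a nonsingular affine image of the model. When discussing G, we use "above", "below" and the left-to-right order in model coordinates. We call G a *switch with target* v ∈ P∖G if the following hold.

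- **(A1)** No line through two points of P∖G meets conv G.
- **(A2)** Every point of P∖G other than v lies either above all lines spanned by G (an *upper* point) or below all of them (a *lower* point). The point v lies below the line qt and above all the others. We also call v upper.

By (A2), for c ∈ G and z ∉ G the line cz separates the points of G before c from those after c. The only exceptions concern the triple {q, t, v}.

By moving each b_i very slightly, we can put q above e_i (sign s_i = 1) or below e_i (sign s_i = 0). These choices are independent and change no other orientation. We always count on perturbed sets with no collinear triple.

For J ⊆ {1,…,3n}, *state J* has s_{i₀} = s_m = 1 and, for 1 ≤ j ≤ 3n,

$$(s_j,s_{m-j})=\begin{cases}(1,0)&j\in J,\\(0,1)&j\notin J.\end{cases}$$

For a plane graph H define a vector χ_G(H) as follows. It is (0,0) unless H contains both e_{i₀} and qv. If H contains both, it is (1,0) when v is the only neighbour of q outside G, and (0,1) otherwise.

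**Lemma 1.** There are vectors ψ_1, …, ψ_{3n} ∈ ℚ² with positive entries, depending only on n and computable in time polynomial in n, with the following property. Let P_J be the point set with the switch G in state J, and let ψ_J = Σ_{j∈J} ψ_j. Let ω(H) be any weight that depends only on

- the edges of H with no end in G, and
- the set of points outside G that have a neighbour in G.

Then

$$\sum_{H\in\mathcal G(P_J)}\omega(H)=\sum_{H\in\mathcal G(P_\emptyset)}\omega(H)\,\bigl(1+\langle\psi_J,\chi_G(H)\rangle\bigr).$$

*Proof.* The sign s_i can affect only pairs of segments whose four ends include a_i, q and b_i. A segment b_i z never crosses a_i q, and a segment a_i z never crosses q b_i. So s_i affects only crossings with e_i.

The total weight of the graphs containing none of e_1, …, e_m is therefore independent of the signs. These chords cross pairwise, so every other graph contains exactly one of them. We compute the total weight of the graphs containing e_i.

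**Step 1: the available segments.** Put

$$K=\{a_1,\dots,a_i,b_i,\dots,b_m\},\qquad T=\{a_i,\dots,a_m,t,b_1,\dots,b_i\}.$$

Their sizes, m+1 and m+2, do not depend on i. Form K⁺ and T⁺ by adding q to K if s_i = 0 and to T if s_i = 1, leaving the other set unchanged.

The segments other than e_i that do not cross e_i fall into three classes.

- *Bottom:* segments within K⁺, and segments from K⁺ to a lower point.
- *Top:* segments within T⁺.
- *Outer:* segments with no end in G; segments from a cap point to an upper point; and, if s_i = 1, the *rays*, which join q to an upper point.

Indeed, every remaining segment has its ends on opposite sides of the line of e_i. Either both ends are in G, or one is outside G and the other is between a_i and b_i in the order of G. In the first case the segment crosses e_i because e_i is a diagonal of conv G. In the second case it does so by (A2).

A segment from a cap point c to an upper point meets conv G only at c, because the upper point is above a supporting line at c. Together with (A1), this shows that **the only outer segments that can cross a top segment are rays**.

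Next, **a bottom segment crosses no top segment, and no outer segment with an end in G**. To see this, note that bottom segments lie weakly below the line of e_i, while top segments and outer segments starting in T⁺ lie weakly above it. Consider an outer segment starting at c ∈ K. It crosses no segment within G, as just observed. It crosses no segment from c′ ∈ K⁺ to a lower point, because the two lie on opposite sides of the line cc′.

Thus, once the set O of outer edges is fixed, the bottom and top edges can be chosen independently. The possible sets O depend on the value of s_i but not otherwise on i. The weight ω does not depend on the top edges.

**Step 2: the bottom edges.** Fix O. Take a concave chain of k points of G∖{t}. Consider the plane sets E of segments within the chain or from the chain to lower points, such that E crosses no edge of O with both ends outside G. Let B_k(x) be the sum of ω(O∪E) x^{|E|} over these sets.

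This polynomial depends only on k, not on the chain. By (A1) and (A2), the order-preserving bijection between two such chains, extended by the identity outside G, preserves all orientations. It also preserves ω.

If s_i = 1, then e_i joins consecutive points of the chain K, and none of the segments under consideration crosses it. So the bottom edges have weighted generating polynomial B_{m+1}/(1+x).

If s_i = 0, change s_i to 1. This changes no crossing between segments other than e_i, and it makes K∪{q} a concave chain. We want the sets E on this chain that omit e_i. In a set containing e_i, the only possible edges at q are qa_i and qb_i, and both can be chosen freely. So the bottom polynomial is

$$B_{m+2}-x(1+x)^2\,\frac{B_{m+1}}{1+x}.$$

For either sign, the bottom polynomial is independent of i.

**Step 3: the top edges.** Suppose O has no ray. Then all top segments are available. The set T⁺ is a convex (m+2)-gon, together with a point just inside its side e_i if s_i = 1. So the top polynomial is independent of i.

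Suppose O has a ray. By (A2), the ray qv leaves conv G through the side t b_1, and every other ray leaves through the side a_m t. Since q is next to e_i, a ray crosses exactly those top segments that join cap points on different sides of its exit.

The available top segments are therefore those within two sets in convex position, shown in the table. Segments from different sets do not cross.

| Rays in O | The two sets | Number of choices |
|---|---|---|
| some, but not qv | {q, a_i,…,a_m} and {q, t, b_1,…,b_i} | φ_0(i) = g(m+1−i) g(i+1) |
| only qv | {q, a_i,…,a_m, t} and {q, b_1,…,b_i} | φ_1(i) = g(m+2−i) g(i) |
| qv and others | {q, a_i,…,a_m} and {q, b_1,…,b_i} | φ_2(i) = κ g(m+1−i) g(i) |

In the last row the segment qt is also available and crosses no available segment. It accounts for the factor κ, which is 2 for plane graphs and 1 for triangulations. In a triangulation the top part must be maximal, and in each row its size is then independent of i.

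**Step 4: cancellation.** Sum over O, and in the case of triangulations keep only graphs with τ edges. The total weight of the graphs containing e_i is

$$L\quad\text{if }s_i=0,\qquad\qquad U+\sum_{r=0}^2\varphi_r(i)N_r\quad\text{if }s_i=1,$$

where L, U, N_0, N_1, N_2 depend neither on i nor on the signs.

Adding j to J therefore increases the weighted count by Σ_r (φ_r(j) − φ_r(m−j)) N_r. The term r = 0 vanishes, because φ_0(j) = φ_0(m−j).

Taking i = i₀ shows that, for r = 1, 2, the number φ_r(i₀)N_r is the r-th coordinate of Σ_{H∈𝒢(P_∅)} ω(H) χ_G(H). So the identity holds with

$$\psi_j=\left(\frac{\varphi_1(j)-\varphi_1(m-j)}{\varphi_1(i_0)},\ \frac{\varphi_2(j)-\varphi_2(m-j)}{\varphi_2(i_0)}\right).$$

Up to the factor κ, the numerators are g(j)g(m−j+k) − g(j+k)g(m−j) for k = 2 and k = 1. They are positive by (1), since j < m−j. ∎

## 4. Forcing many edges at once

**Lemma 2.** Suppose P contains n disjoint switches, each with m = 6n+2, whose targets lie in no switch. Let P_J be the set with every switch in state J. There is a vector ψ with positive entries, depending only on n, such that

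$$W=\sum_{H\in\mathcal G(P_\emptyset)}\ \prod_G\langle\psi,\chi_G(H)\rangle$$

can be computed in polynomial time from O(n²) values Z(P_J).

*Proof.* Apply Lemma 1 to the switches one at a time, taking ω to be the product of the factors already produced. This is allowed. For two switches G̃ ≠ G, the vector χ_{G̃} depends only on edges avoiding G and on whether the point q of G̃ has a neighbour in G. We obtain Z(P_J) = f(ψ_J), where

$$f(u)=\sum_{H\in\mathcal G(P_\emptyset)}\prod_G\bigl(1+\langle u,\chi_G(H)\rangle\bigr).$$

This is a polynomial in two variables of degree at most n. The number W is the value at ψ of its homogeneous part of degree n.

Suppose some n of the vectors ψ_j are parallel, and let ψ be one of them. Their partial sums, including the empty sum, are n+1 distinct multiples of ψ. Univariate interpolation along this line gives W.

Otherwise, among the 3n vectors we can greedily select n disjoint non-parallel pairs (α_k, β_k). Put

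$$\Sigma_0=\{0\},\qquad \Sigma_k=\Sigma_{k-1}+\{0,\alpha_k,\beta_k\}.$$

Every element of Σ_n has the form ψ_J.

We claim that no nonzero polynomial of degree at most k vanishes on Σ_k. This is clear for k = 0. If such a polynomial F vanishes on Σ_k, then F(u+α_k) − F(u) and F(u+β_k) − F(u) have degree at most k−1 and vanish on Σ_{k−1}. By induction both are zero. So F has two independent periods. It is therefore constant, and hence zero.

It remains to select few points of Σ_n. Let μ(u) be the vector of all monomials in u of degree at most n. By the claim, μ(Σ_n) spans the whole space of dimension (n+1)(n+2)/2.

For fixed α, the vector μ(u+α) is a linear function of μ(u). So if Q ⊆ Σ_{k−1} and μ(Q) is a basis of the span of μ(Σ_{k−1}), then μ(Q + {0, α_k, β_k}) has the same span as μ(Σ_k). Gaussian elimination reduces this set to a basis again.

After n rounds we have O(n²) points ψ_J, with the sets J known, whose values determine f. We solve for f and take ψ = ψ_1. ∎

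The sum W gives positive weight to exactly those graphs that contain e_{i₀} and qv for every switch. These edges will be our obstacles.

## 5. Rooms and windows

Let Γ be a simple planar graph with ν ≥ 1 vertices, and put d = 2ν+1. We use two kinds of strictly convex polygons, called *rooms*.

- A *vertex room* arises from a 2d-gon whose vertices are alternately *ports* and *anchors*.
- A *connector* arises from a quadrilateral whose vertices are, in order, port, port, anchor, anchor.

In both, each port is opposite an anchor. The room is obtained by replacing each port by a short side, called a *slit*. The opposite anchor is *the anchor of that slit* in the room. All other sides are *walls*.

Each wall has a marked interior point, its *site*. The corners of the rooms and the sites are the *base points*.

**Lemma 3.** In polynomial time one can construct rooms with rational base points such that the following hold.

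- **(R1)** There is one vertex room for each vertex of Γ. The rooms are disjoint, except that each slit of a vertex room is also a slit of one connector, lying on its other side. A shared slit is called a *window*.
- **(R2)** Each edge of Γ has one connector, which shares a window with the room of each of its ends. Every other connector has just one window.
- **(R3)** The *sightline* of a window, which joins its two anchors, passes through one end p of the window. These triples, and the triples formed by a site and the ends of its wall, are the only collinear triples of base points.
- **(R4)** If a segment between two base points meets a slit, then it has an end at an end of that slit, or it is the sightline of that slit.

*Proof.* Take a straight-line plane drawing of Γ in which no two adjacent edges are parallel.

Through each vertex w choose d lines, including the lines of its edges, and number the 2d half-lines cyclically. Since d is odd, opposite half-lines have opposite parity. We can arrange that all edges leave w along even half-lines. To do so, go through the edge lines in angular order, insert at most one extra line before each, and add the remaining lines at the end.

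Intersect the half-lines with a small circle around w. This gives a convex 2d-gon, and we take the points on even half-lines as its ports.

For each edge of Γ, take the segment along it between its two ports. From every unused port draw a short segment radially outward, and call its far end a port too. Erect a thin rectangle on each of these segments. These are the quadrilaterals of the connectors. They are pairwise disjoint and touch the discs only at ports.

For each shared port p, take the line through p and its anchor in the rectangle. Move its anchor in the 2d-gon to the second intersection of this line with the circle. For thin rectangles this is a small move, so the cyclic order is unchanged.

The resulting collinear triples (anchor, port, anchor) are pairwise disjoint. We can therefore perturb all vertices to rational points, keeping these triples collinear and making no other triple collinear. Choose a generic provisional site on every side. Now no port lies in the interior of a segment between base points, except on its own sightline.

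At each port p there is an open set of lines that meet the one or two polygons at p only in p, and that separate them if there are two. Choose a generic point p′ very close to p on such a line. Replace each of these polygons by its convex hull with p′. This creates the slit pp′.

Finally, move each site slightly onto its new wall, avoiding all other lines spanned by base points. If the slits are short enough, (R1)–(R4) hold. ∎

**Precision.** Here and in the next section there are only a bounded number of successive "sufficiently small" parameters. Each must satisfy polynomially many inequalities of bounded degree, each involving a bounded number of earlier coordinates. Each generic choice must avoid polynomially many lines, and can be made from polynomially many candidates on a fine grid or equally spaced on a segment. So polynomial time and polynomially many bits suffice. At the end we clear denominators.

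## 6. The point sets

Let n be twice the number of walls, and m = 6n+2. We put two switches on each wall.

Direct the wall so that its room is on the left. Suppose its site divides it in the ratio ℓ′ : ℓ, where ℓ + ℓ′ = 1. For a small η > 0, form the following *picture*:

- G = (η,0) + η²·(model);
- G′, the mirror image of G in the Y-axis, with points a′_i, q′, t′, b′_i;
- v = (ℓ, 8ℓ) and v′ = (−ℓ′, 8ℓ′).

Every line spanned by G passes within O(η²) of (η,0) and has slope greater than 1. So G′ and v′ lie above all these lines. Since 6 < 8 < 12.9, the point v lies below qt and above all the others.

No line through two points of G′ ∪ {v,v′} meets conv G. Indeed, apart from vv′, these lines pass within O(η²) of (−η,0) and have slope of absolute value greater than 1.

The mirror statements hold for G′. Thus, within the picture, G and G′ are switches with targets v and v′. For small η, the order type of the picture is independent of ℓ and is mirror-symmetric.

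Map the picture affinely so that v′ and v go to the start and the end of the wall, and the vector (0,1) goes to δ times an inward normal of the wall. The image points, including the two corners, *belong to* the wall. The *base point* of a switch point is the site of its wall, and the base point of a corner is the corner itself.

Let P consist of all corners and all switch points. Choose η sufficiently small, and then δ sufficiently small. By (R3) we have:

- **(F1)** Three points, no two of which belong to a common wall, have the orientation of their base points.
- **(F2)** Let c and c′ belong to a wall, with c to the left of c′ in its picture, and let z not belong to it. Then (c, c′, z) is counterclockwise exactly when the base point of z is on the room's side of the wall's line.

**Each G, and likewise each G′, is a switch in P.** Property (A2) follows from the picture and (F2). For (A1), let z, z′ ∉ G. We check that the orientation of (z, z′, c) is the same for all c ∈ G.

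- If both z and z′ belong to the wall of G, this holds in the picture.
- If exactly one does, use (F2) and the fact that the points of G are consecutive in the picture's left-to-right order.
- If neither does, use (F2) when z and z′ share another wall, and (F1) otherwise.

The only collinear triples of P are the triples (a_i, q, b_i) of the switches and the sightline triples. Each contains a point, b_i or p, that lies in no other collinear triple. So we can resolve them independently by tiny moves. The line of each such triple has points of P on both sides, so the set of hull vertices is unaffected.

Call a window pp′ *open* if p is moved away from p′, so that the sightline crosses the window. Call it *closed* if p is moved toward p′. For a set S of windows, let P_{S,J} be the point set in which exactly the windows in S are open and all switches are in state J. It has O(n²) = O(ν⁴) points, no three collinear.

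## 7. Evaluating the forced count

Let F consist of the edges e_{i₀} and qv of all switches. It is a plane graph. Its edges on one wall do not cross. Edges on different walls are far apart or share a corner.

Consider a sightline and the window end p that it passes. Before the perturbation, the sightline consists of one diagonal in each of the two rooms. So the sites of the two walls at p lie on the side of the sightline opposite to p′. If the window is closed, the sightline therefore crosses the edges of F ending at p. If the window is open, it crosses no edge of F.

Define

$$W_S(x)=\sum_{H}x^{|H|}\prod_G\langle\psi,\chi_G(H)\rangle ,$$

where H ranges over the plane graphs on P_{S,∅} containing F, and ψ is the vector of Lemma 2. Call a set of windows *compatible* if no two of them belong to the same room.

**Lemma 4.** There is a rational function λ(x) such that, for every S,

$$W_S(x)=W_\emptyset(x)\sum_{M\subseteq S\ \text{compatible}}\lambda(x)^{|M|}.$$

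Both λ(1) and the limit of λ(x) as x → ∞ are finite and positive.

*Proof.* Call a segment *admissible* if it crosses no edge of F. Crossings between segments other than sightlines do not depend on S.

**Step 1: the rooms are sealed.** The *spine* of a wall is the path

$$v',\ q',\ a'_{i_0},\dots,a'_1,\ a_1,\dots,a_{i_0},\ q,\ v .$$

It is X-monotone in the picture. No admissible segment crosses it. By symmetry it suffices to check the following edges.

- The edge qv is in F.
- A segment crossing a_{i₀}q also crosses e_{i₀}, since q lay on e_{i₀} before the perturbation.
- The edge a_j a_{j+1} is a side of conv G joining consecutive points of G. By (A1) and (A2), nothing crosses it.
- The edge a′_1 a_1 is a side of the convex hull of the picture, so no segment with both ends belonging to the wall crosses it. Its ends are consecutive in the picture, so by (F2) no segment with exactly one such end crosses it. By (R3), all other segments stay away from the site.

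By (R4), a slit can be crossed only by its own sightline, and this happens exactly when it is an open window.

For a room R, let V_R be the set of points belonging to its walls. Let R̂ be the simple polygon bounded by its spines and slits. The polygons R̂ have disjoint interiors, and every point of the set that lies in R̂ belongs to V_R.

Each admissible segment other than a sightline is a boundary edge of some R̂, or runs inside one R̂, or runs outside all of them. An open sightline lies in the two polygons adjoining its window.

For a switch on a wall of R, every ray other than qv leaves q on the upper side of the spine. If admissible, it therefore runs inside R̂. So for H ⊇ F, the weight of that switch depends only on the edges inside R̂.

**Step 2: factorization.** Two sightlines entering the same room cross, because they follow distinct main diagonals of its original 2d-gon or quadrilateral. Sightlines with no common room do not cross. Hence the possible sets of sightlines in H correspond to the compatible sets M ⊆ S.

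Let A_R(x) be the generating polynomial of the plane sets of admissible segments inside R̂, weighted by the factors of the switches of R. For a window σ of R, let A_{R,σ}(x) be the same sum restricted to sets that do not cross the sightline of σ when σ is open.

Given M, the choices in different polygons, on their boundaries, and outside them are independent. Consider the sightline of a window σ between R and R′. Including it contributes a factor x, excludes the otherwise optional edge σ, and restricts the choices in the two rooms. So it multiplies the count by

$$\frac{x}{1+x}\cdot\frac{A_{R,\sigma}(x)}{A_R(x)}\cdot\frac{A_{R',\sigma}(x)}{A_{R'}(x)}. \tag{2}$$

**Step 3: the factor (2) is the same for all windows.** Order V_R counterclockwise around R, using the left-to-right order of the picture on each wall. By (F1), (F2) and the convexity of R, three points of V_R not all on one wall are oriented according to this cyclic order. Triples on one wall are oriented as in the picture in state ∅. That order type is the same for every wall and is mirror-symmetric.

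Hence the cyclic pattern of walls and slits determines the order type of V_R. It therefore determines the admissible segments inside R̂, their crossings, and the weights.

The line of an open sightline meets conv V_R exactly between the anchor and the window. So a segment inside R̂ crosses the sightline exactly when the anchor and the window separate its ends in the cyclic order.

Any two pairs (vertex room, window) have the same pattern up to rotation. Any two pairs (connector, window) have the same pattern up to rotation and reflection. Every window joins a vertex room to a connector. Therefore (2) is a single function λ(x), and the formula follows.

**Step 4: positivity.** The polynomial W_∅ is a positively weighted count of the plane graphs on P_{∅,∅} containing F. For a window σ, the polynomial λW_∅ = W_{{σ}} − W_∅ is a positively weighted count of the plane graphs on P_{{σ},∅} containing F and the sightline of σ.

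Both required edge sets are plane, so both extend to triangulations. Thus both polynomials have nonnegative coefficients and degree exactly τ. Their ratio is positive at x = 1 and has a finite positive limit. ∎

## 8. Proof of the theorem

Suppose we have an oracle for Z. For any S, Lemma 2 applied to the sets P_{S,J} computes a number w_S in polynomial time. For plane graphs, w_S = W_S(1). For triangulations, w_S is the coefficient of x^τ in W_S. In both cases w_∅ > 0.

Take x = 1 or x → ∞ in Lemma 4, respectively. This gives a constant λ > 0, independent of S, with

$$\frac{w_S}{w_\emptyset}=\sum_{M\subseteq S\ \text{compatible}}\lambda^{|M|}.$$

Taking S to be a single window determines λ.

For each D ∈ {ν, …, 2ν}, choose a set S_D containing exactly D windows of each vertex room, including all windows that correspond to edges of Γ. A compatible subset of S_D is a choice of at most one of the D windows at each vertex, such that no edge of Γ is chosen from both ends.

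Apply inclusion–exclusion over sets of edges chosen from both ends. Such a set must be a matching of Γ. If Γ has M_k matchings with k edges, we obtain

$$\frac{w_{S_D}}{w_\emptyset}=\sum_{k=0}^{\lfloor\nu/2\rfloor}M_k\,(-\lambda^2)^k\,(1+D\lambda)^{\nu-2k}.$$

Dividing by (1+Dλ)^ν gives the value of the polynomial Σ_k M_k y^k at y = −λ²/(1+Dλ)². Since λ > 0, these ν+1 arguments are distinct. Interpolation gives every M_k, and hence the number of matchings of Γ.

The reduction makes polynomially many queries, each on O(ν⁴) points with no three collinear. All numbers involved have polynomially many bits. By Jerrum's theorem, computing Z is #P-hard. ∎

The reduction relies on exact cancellation, so it does not address approximate counting. It also leaves open the complexity of counting non-crossing perfect matchings, spanning trees and polygonizations.
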